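\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fl{\mathfrak l}
\newcommand\ft{\mathfrak t}
\newcommand\fq{\mathfrak q}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fu{\mathfrak u}
\newcommand\BB{\mathcal B}
\newcommand\CC{\mathcal C}
\newcommand\DD{\mathcal D}
\newcommand\GG{\mathcal G}
\newcommand\KK{\mathcal K}
\newcommand\UU{\mathcal U}
\newcommand\VV{\mathcal V}
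\newcommand\mlog{\operatorname{\mathsf{lg}}}
\newcommand\mexp{\mathsf e}
\newcommand\one{\mathbf 1}
\newcommand\reg{^{\mathrm{reg}}}
\newcommand\der{_{\mathrm{der}}}
\newcommand\pair[2]{\langle #1,#2\rangle}
\newcommand\term[1]{\textbf{#1}}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Fr{Fr}

\title[Irreducible characters on the whole group]
{On the motivic nature of irreducible $p$-adic characters on the whole group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper describes the Harish-Chandra character of an arbitrary
irreducible, smooth representation of a reductive group over a
non-Archimedean local field, at all regular semisimple elements. The only
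hypothesis is that the residual characteristic exceeds a bound depending on
the rank of the group. We prove that, on each maximal torus, the character is
a linear combination of a bounded number of terms, each of which is the
product of a quasi-character of the torus and a specialization of one fixed
motivic exponential function. We also prove a $p$-adic counterpart of
Harish-Chandra's description of characters of real groups: the regular set of
the torus is divided into explicit chambers, on each of which the character
is a linear combination of the same quasi-characters, with constant
coefficients. The motivic function and the number of terms depend neither on
the field nor on the representation.
\end{abstract}

\maketitle

\section*{Introduction}

The irreducible characters of finite groups of Lie type, and those of real
reductive groups, have descriptions whose size does not grow with the
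representation. In both cases, a character is assembled from a bounded number
of characters of tori, together with functions, such as Green functions or
Weyl denominators, that belong to the group. The program of Hales
\cite{hales} asks for a field-independent description of harmonic analysis on
$p$-adic groups, in which the functions belonging to the group are to come
from motivic integration.

For characters, this program was taken up by Gordon \cite{gordon} in depth
zero, and by Cluckers, Cunningham, Gordon and Spice \cite{CCGS} in positive
depth. The latter authors consider certain toral supercuspidal
representations of symplectic and split special orthogonal groups. They show
that, up to a constant, the character of such a representation is a motivic
exponential function, in the sense of \cite{CL}, on a neighbourhood of the
identity that shrinks as the depth grows. They express the hope that all
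supercuspidal characters are of this nature, and end with the expectation
that characters can be described on the whole group once multiplicative
characters are admitted. The difficulty caused by multiplicative characters
is also discussed in \cite[\S5.6]{CGH3}.

Here we confirm this expectation, for all irreducible representations of all
connected reductive groups, provided that the residual characteristic is
large compared with the rank. If $\pi$ is such a representation and $T$ is a
maximal torus, then
\[
\Theta_\pi(\gamma)=\sum_{i=1}^N a_i\,\xi_i(\gamma)\,\mathsf F(b_i,\gamma)
\]
for every regular $\gamma\in T$. The $a_i$ are complex numbers, the $\xi_i$
are quasi-characters of $T$, and the $b_i$ are tuples of parameters. The
integer $N$ and the motivic exponential function $\mathsf F$ depend only on
the rank. See Theorem \ref{thm:motivic}. There is no condition on the depth
of $\pi$, on the characteristic of the field, or on its ramification.

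The $\xi_i$ play the part of the exponentials $e^{w\lambda}$ in
Harish-Chandra's formula \cite{HC65} for a character of a real group on a
connected component of the regular set of a Cartan subgroup. We define
\emph{chambers} in a $p$-adic torus by fixing the leading terms of those
numbers $\alpha(\gamma)-1$ that are small, and prove that $\Theta_\pi$ is a
linear combination of the $\xi_i$ on each chamber. The restrictions of the
$\xi_i$ to the pro-$p$ part of $T$ come from a single Weyl group orbit, which
replaces the infinitesimal character. See Theorem \ref{thm:chambers}.

The closest earlier results are the formulas for tame supercuspidal
characters of Adler--Spice \cite{AS}, Spice \cite{spice1,spice2} and
Fintzen--Kaletha--Spice \cite{FKS}, which build on the expansions of
Kim--Murnaghan \cite{KM1,KM2}. They expand the character, about a suitable
approximation to $\gamma$, in Fourier transforms of orbital integrals on a
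centralizer. Kaletha \cite{kaletha} observed that, for regular supercuspidal
representations and sufficiently shallow elements, one recovers the shape of
Harish-Chandra's formula for the discrete series. Our proofs do not use these
formulas, or a classification of representations.

We turn to the method. An invariant distribution can be descended to a
centralizer in two ways: near a good semisimple element, and, after Fourier
transform, near a good element of the dual Lie algebra. Iterating the second
kind of descent produces test functions that we call \emph{wave packets}.
Each has a \emph{frequency}, which is a character of the pro-$p$ part of a
torus. We show that wave packets span all test functions modulo conjugation
(Proposition \ref{prop:span}); the proof is a variant of DeBacker's descent
in the building \cite{debacker}. We then show that the two descents commute
up to a Gauss sum (Lemma \ref{lem:square}), of the kind found in
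\cite{waldspurger,AS,spice1}. It follows that the property of having only
prescribed frequencies passes to centralizers. This is our replacement for
the radial components of invariant differential operators, and it gives the
formula on chambers. The same commutation shows that descent on the Fourier
side is given by a motivic kernel of very small support. On that support, a
multiplicative character of any depth is a constant times an additive
character, and so it can be taken out of the integral (Proposition
\ref{prop:motivic}). This is why no exponential map is needed.
Deligne--Lusztig theory and Casselman's theorem then carry the results from
the topologically unipotent set to the whole group.

In sum, a bounded list of numbers, parameters and quasi-characters determines
every value of an irreducible character, by a rule that is the same for all
fields and all representations.

\tableofcontents

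\section{Preliminaries}

\subsection{Groups and filtrations}\label{sub:groups}
Let $F$ be a non-Archimedean local field, of any characteristic, with residue
field $k$ of characteristic $p$. Let $G$ be a connected reductive $F$-group
of absolute rank $n$, with absolute Weyl group $W$. We use the same letter
for an $F$-group and its group of $F$-points, and the corresponding Gothic
letter for its Lie algebra. Tori are defined over $F$, and roots are absolute
roots.

The word \term{bounded}, applied to a number, means bounded in terms of $n$
alone, and $N$ denotes such a bound. We assume throughout that $p>p_0$, where
$p_0$ depends only on $n$. Both $N$ and $p_0$ will be enlarged finitely many
times. Recall that there are only finitely many root data of rank $n$, and
finitely many conjugacy classes of finite subgroups of $\GL_n(\Z)$.

Let $E$ be the compositum of the Galois extensions of $F$ whose group is
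isomorphic to a finite subgroup of $\GL_n(\Z)$. These extensions are tame, so
$[E:F]$ is bounded and prime to $p$. Every maximal torus of $G$ splits over
$E$. \emph{We normalize the valuation by $\ord(E^\times)=\Z$.} Fix a
character $\psi$ of $F$ that is trivial on the maximal ideal but not on the
ring of integers, and extend it to $E$ by composing with
$[E:F]^{-1}\tr_{E/F}$.

We call a connected reductive $F$-subgroup $L$ of $G$ \term{full} if it
contains a maximal torus of $G$. Its building $\BB(L)$ is identified with a
subset of $\BB(G)$, compatibly with the Moy--Prasad filtrations $L_{x,t}$ and
$\fl_{x,t}$. We put $L_t=\bigcup_xL_{x,t}$ and $\fl_t=\bigcup_x\fl_{x,t}$,
and similarly for $t+$; these sets are open and closed. We use the following
standard facts (see \cite{AD,KP} for the first three).
\begin{enumerate}
\item[(a)] Buildings and filtrations (of positive index, for groups) satisfy
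tame Galois descent. Every point of $\BB(L)$ lies in $\BB(T)$ for a maximal
torus $T\subseteq L$.
\item[(b)] For such a torus, $\ft\cap\fl_t=\ft_t$, and $T\cap L_t=T_t$ if
$t>0$. The filtrations of $\ft$ and $T$ jump only at integers.
\item[(c)] For $t>0$, isogenies of degree prime to $p$ are bijective on
filtration subgroups. Thus $L_{x,t}=Z(L)^\circ_t\times(L\der)_{x,t}$, and
$\gamma\in(T\cap L\der)_{0+}$ lies in $T_t$ if and only if
$\ord(\alpha(\gamma)-1)\ge t$ for all roots $\alpha$ of $L$. The same holds
for Lie algebras and all $t$.
\item[(d)] The number of conjugacy classes of maximal tori in $L$ is bounded.
(They all split over $E$, and the relevant sets $H^1(E/F,\cdot)$ have bounded
order by Tate--Nakayama duality.)
\item[(e)] If $A$ is a $\Z_{(p)}$-module, then the stabilizer in $W$ of an
element of $X^*(T)\otimes A$, or of $X_*(T)\otimes A$, is generated by
reflections. (An element fixed by a subgroup $W_1$ lies in
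$X^*(T)^{W_1}\otimes A$, because $p\nmid|W|$.)
\end{enumerate}

\subsection{A substitute for the logarithm}
Let $\varrho$ be the sum of the adjoint representation and a faithful
representation of the torus $G/G\der$, the latter chosen once and for all for
each Galois lattice. Put $\pair XY=\tr(d\varrho(X)d\varrho(Y))$. Since
$p>p_0$, the lattice dual to $\fl_{x,t}$ under $\psi\pair\cdot\cdot$ is
$\fl_{x,(-t)+}$, for every full $L$ (compare \cite[Proposition 4.1]{AR}). If
$H\subseteq L$ is full and $x\in\BB(H)$, then
$\fl_{x,t}=\fh_{x,t}\oplus\fh^\perp_{x,t}$. We use self-dual measures, and
put $\hat f(X)=\int_\fl f(Y)\psi\pair XY\,dY$.

Let $\pr$ be the orthogonal projection from the endomorphisms of the space of
$\varrho$ onto $d\varrho(\fg)=\fg$. Following the idea of the
quasi-logarithms of \cite{KV}, we put
\[
\mlog(g)=\pr\bigl((\varrho(g)-1)-\tfrac12(\varrho(g)-1)^2\bigr).
\]
This map is equivariant, so it carries each full subgroup into its Lie
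algebra.

\begin{lemma}\label{lem:log}
Let $L$ be full, $x\in\BB(L)$, and $a,b>0$. Let $g\in L_{x,a}$,
$h\in L_{x,b}$, and $U=\mlog h$.
\begin{enumerate}
\item The map $\mlog$ is a homeomorphism $L_{0+}\to\fl_{0+}$ that preserves
Haar measure. It carries $gL_{x,b}$ onto $\mlog g+\fl_{x,b}$, and induces the
Moy--Prasad isomorphism on $L_{x,b}/L_{x,2b}$.
\item We have $\mlog(gh)\equiv\mlog g+D_gU\pmod{\fl_{x,2b}}$, where $D_g$ is
a linear map commuting with the centralizer of $g$, and $D_g-1$ raises depth
at $x$ by at least $a$.
\item The operator $\Ad(h)-1-\ad U-\frac12(\ad U)^2$ raises depth at $x$ by
at least $3b$.
\end{enumerate}
\end{lemma}

\begin{proof}
By duality, $\pr$ carries operators that raise depth by $t$ into $\fg_{x,t}$.
Over $E$, the element $h$ is a product of root elements and a torus element.
Modulo depth $3b$, each factor is mapped by $\varrho$ to an operator
$1+V+\frac12V^2$ with $V\in\fg(E)_{x,b}$, and operators of this form are
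closed under products. Hence $\varrho(h)\equiv1+U+\frac12U^2$, which gives
(3). Expanding $\mlog(gh)$ gives (2), with $D_g$ the differential at $1$ of
$h\mapsto\mlog(gh)$. Successive approximation, in an apartment containing $x$
and $y$, now shows that $\mlog$ maps $L_{x,a}\cap L_{y,a}$ bijectively onto
$\fl_{x,a}\cap\fl_{y,a}$, and maps cosets onto cosets. This gives (1).
\end{proof}

We write $\mexp$ for the inverse of $\mlog$, and identify functions and
distributions on $L_{0+}$ with their counterparts on $\fl_{0+}$, extended by
zero to $\fl$. Distributions are regarded as generalized functions. Two test
functions are \term{equivalent}, written $f\sim f'$, if every invariant
distribution takes the same value on them.

\subsection{Good elements}
Let $T$ be a maximal torus and $t\in\Z$. An element $Y_0\in\ft_t$ is
\term{$t$-good} if, for each root $\alpha$ of $G$, the number $\alpha(Y_0)$
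is $0$ or has valuation $t$. It is \term{good of depth $t$} if also
$Y_0\notin\ft_{t+}$. For $t\ge1$, we define $t$-good elements
$\gamma_0\in T_t$ in the same way, using $\alpha(\gamma_0)-1$. Every
$Y\in\ft_t$ is congruent modulo $\ft_{t+}$ to a $t$-good element, namely its
projection to the centre of the twisted Levi subalgebra with roots
$\{\alpha:\ord\alpha(Y)>t\}$. The same is true in $T_t$.

The next lemma is standard; see \cite[\S2.3]{adler} and \cite[\S2.3]{KM1}.

\begin{lemma}\label{lem:descent}
Let $L$ be full, let $Y_0\in\fl$ be $t$-good, and put $H=C_L(Y_0)$.
\begin{enumerate}
\item If $x\in\BB(L)$ and $Y\in(Y_0+\fh_{t+})\cap\fl_{x,t}$, then
$x\in\BB(H)$, and $\ad Y$ maps $\fh^\perp_{x,b}$ onto $\fh^\perp_{x,b+t}$ for
all $b$.
\item If $x\in\BB(H)$, $Y\in Y_0+\fh_{x,t+}$ and $a>t$, then the adjoint
action maps $L_{x,a-t}\times(Y+\fh_{x,a})$ onto $Y+\fl_{x,a}$, carrying
uniform measure to uniform measure.
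\item The adjoint action identifies $L\times^H(Y_0+\fh_{t+})$ with an open
and closed subset of $\fl$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalues of $\ad Y$ on $\fh^\perp$ have valuation $t$. Taking
determinants gives the last assertion of (1) when $x\in\BB(H)$. In general,
work over $E$, and write $x=ux_0$, with $x_0$ in the building of $H$ and $u$
in the unipotent radical $U$ of a parabolic subgroup with Levi factor $H$.
Then $Y\in\fh_{x_0,t}$ and $\Ad(u^{-1})Y\in Y+\fu_{x_0,t}$. The orbit map
$U\to Y+\fu$ is injective, and maps $U_{x_0,0}$ onto $Y+\fu_{x_0,t}$. So $u$
fixes $x_0$. Part (2) follows from (1) by successive approximation.

The map in (3) is submersive. If $g$ carries one element of $Y_0+\fh_{t+}$ to
another, then it normalizes $\fh$, which is the sum of the generalized
eigenspaces for the eigenvalues of valuation greater than $t$, and it fixes
$Y_0$ modulo higher depth. So $g\in H$, by \S\ref{sub:groups}(e). As $Y_0$
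varies, the images partition $\fl_t$, so each is closed.
\end{proof}

By (3), an invariant distribution $\tau$ on $\fl$ restricts to an
$H$-invariant distribution $\tau_H$ on $Y_0+\fh_{t+}$, and every
$H$-invariant distribution on that set arises in this way. By (2),
\begin{equation}\label{eq:mean}
\text{the mean of $\tau$ on $Y+\fl_{x,a}$ equals the mean of $\tau_H$ on
$Y+\fh_{x,a}$.}
\end{equation}

If $s\ge1$ and $\gamma_0\in L$ is $s$-good, then so is $Y_0=\mlog\gamma_0$,
and $H=C_L(\gamma_0)^\circ$. We write $\tau_{\gamma_0}$ for the distribution
$h\mapsto\tau_H(\gamma_0h)$ on $H_{s+}$. Let $r>s$, and let $f$ be a function
on $H_{x,s+}/H_{x,r}$. Let $f^\sharp$ be the $L_{x,r}$-invariant function
supported on $\gamma_0H_{x,s+}L_{x,r}$ with $f^\sharp(\gamma_0h)=f(h)$. Then
\eqref{eq:mean} reads
\begin{equation}\label{eq:sharp}
\tau(f^\sharp)=\vol(\fh^\perp_{x,r})\,\tau_{\gamma_0}(f).
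\end{equation}

\section{Wild parameters and chambers}

\subsection{Wild characters}
A \term{wild character} of a full subgroup $L$ is a smooth character of
$(L/L\der)_{0+}\cong Z(L)^\circ_{0+}$, viewed as a class function on
$L_{0+}$. Since $p\nmid[E:F]$, it has a unique Galois-invariant extension to
the corresponding group over $E$, which we denote by the same letter. Its
depth is an integer, taken to be $0$ for the trivial character.

A \term{generic pair} of depth $r\ge1$ is a pair $(\Gamma,\phi)$, where
$\Gamma\in\fg$ is good of depth $-r$, and $\phi$ is a wild character of
$C_G(\Gamma)$ such that $\phi(h)=\psi\pair\Gamma{\mlog h}$ for all
$h\in C_G(\Gamma)_r$. By \S\ref{sub:groups}(c), every such $\Gamma$ is part
of a generic pair.

\begin{definition}
A \term{spectrum} $S$ for $L$ assigns to each maximal torus $T\subseteq L$ a
finite set $S_T$ of smooth characters of $T(E)_{0+}$, compatibly with
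conjugation by $L(E)$. We put $|S|=|S_T|$.
\end{definition}

A spectrum for $L$ is also a spectrum for each full subgroup of $L$.

\subsection{The wild parameter of a representation}\label{sub:yu}
In this subsection, $G$ may be replaced by any full subgroup. Let $T$ be a
maximal torus and $\theta$ a character of $T_{0+}$. For each root $\alpha$,
let $r_\alpha$ be the depth of $\theta\circ\alpha^\vee$ on the principal
units of $E$. The roots with $r_\alpha=0$ define a twisted Levi subgroup
$G_\theta$, and $\theta$ is the restriction of a wild character of
$G_\theta$.

For $x\in\BB(T)$, let $K_x=K_x(\theta)$ be the group of $F$-points of the
group generated by $T(E)_{0+}$ and the root groups
$U_\alpha(E)_{x,(r_\alpha/2)+}$. Define $J_x=J_x(\theta)$ in the same way,
with $U_\alpha(E)_{x,r_\alpha/2}$ whenever $r_\alpha>0$. These groups depend
only on $(G_\theta,\theta,x)$, so they are defined for all
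$x\in\BB(G_\theta)$. The analogous groups for a full subgroup $H\supseteq T$
are $K_x\cap H$ and $J_x\cap H$. Let $\GG_x$ be the stabilizer in $G_\theta$
of the image of $x$ in the reduced building of $G$.

By successive approximation, $\theta$ is a product of characters from generic
pairs of distinct depths. So these are the groups of Yu's construction, and
they have the following properties \cite[\S\S4, 11]{yu}, \cite[\S7]{KY}.
\begin{itemize}
\item The character $\theta$ extends to a character of $K_x$, again written
$\theta$, that is trivial (over $E$) on root groups. The group $\GG_xJ_x$
normalizes $(K_x,\theta)$.
\item The quotient $\VV_x=J_x/K_x$ is a symplectic space over $\mathbb F_p$,
under $\theta([\cdot,\cdot])$.
\item The irreducible representation of $J_x$ lying over $\theta$, which is a
Heisenberg representation, extends to a representation $\kappa_x$ of
$\GG_xJ_x$. The group $\GG_x$ acts by a character times the Weil
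representation of $\Sp(\VV_x)$.
\end{itemize}
We extend the factors of $\theta$ to characters with values in
$\mu_{p^\infty}$. Then the character of $\kappa_x$ takes its values in
$\Q(\mu_{p^\infty})$.

The following is a form of the principle that intertwining implies conjugacy
(compare \cite{yu,KY,DF}).

\begin{lemma}\label{lem:intertwine}
Suppose that $\theta$ and $\theta'$ agree on
$K_x(\theta)\cap K_{x'}(\theta')$. Then a $J_x(\theta)$-conjugate of
$(G_\theta,\theta)$ equals a $J_{x'}(\theta')$-conjugate of
$(G_{\theta'},\theta')$. Every element of $G$ that intertwines $(K_x,\theta)$
lies in $J_xG_\theta J_x$.
\end{lemma}

\begin{proof}
We use induction on the larger depth $r$, the case $r=0$ being trivial. On
$G_{x,(r/2)+}$, the character $\theta$ is $\psi\pair X{\mlog(\cdot)}$, where
$X\in\Gamma+\ft_{(-r)+}$ and $\Gamma$ is $(-r)$-good. Define $X'$ and
$\Gamma'$ similarly. By hypothesis, $X+\fg_{x,-r/2}$ and $X'+\fg_{x',-r/2}$
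have a common element $X_1$, which we may take to be regular semisimple.

We may conjugate $(T,\theta)$ by $G_{x,r/2}\subseteq J_x(\theta)$, and
similarly for $\theta'$. By Lemma \ref{lem:descent}(2), we can thus arrange
that $\Gamma$ and $\Gamma'$ lie in the Cartan subalgebra of $X_1$, and are
congruent to $X_1$ modulo depth $(-r)+$. They then have the same centralizer
$G'$. If $(\Gamma,\phi)$ is a generic pair, then $\theta\phi^{-1}$ and
$\theta'\phi^{-1}$ have depth less than $r$, and the inductive hypothesis
applies in $G'$. The last assertion follows, since the normalizer of
$(G_\theta,\theta)$ is $G_\theta$ by \S\ref{sub:groups}(e).
\end{proof}

Every irreducible, smooth representation $\pi$ of $G$ contains some
$(K_x,\theta)$. This is due to Fintzen \cite{fintzen}, and also follows from
\S\ref{sub:traces}. Any two such characters in $\pi$ intertwine. By the
lemma, the $G(E)$-conjugates of $(T,\theta)$ form a spectrum $S(\pi)$ that
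depends only on $\pi$. We call it the \term{wild parameter} of $\pi$. Each
$S(\pi)_T$ is one $W$-orbit. It is the same kind of invariant as the wild
inertia parameter studied by Dat and Fintzen \cite{DF}.

\subsection{Motivic exponential functions}\label{sub:motivic}
We use motivic exponential functions in the Denef--Pas language, as
introduced in \cite{CL} and recalled in \cite[\S2]{CGH3}. Such a function
$\mathsf F$ has a specialization $\mathsf F_{F,\psi}$ for each local field
(with a uniformizer) and each $\psi$ as above. The class contains the
characteristic functions of definable sets and the composites of $\psi$ with
definable functions. It is closed under sums and products. It is also closed
under integration over some of the variables: in large residual
characteristic, the integral agrees with a motivic exponential function
wherever it converges absolutely (\cite{CGH1}; see \cite[\S2.5]{CGH3}).

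Choose a faithful representation of each split group of rank $n$. By
restriction of scalars from $E$, this embeds $G$ in a general linear group
whose size depends only on $n$. The field $E$, the full subgroups, their Lie
algebras and roots, the isomorphisms between maximal tori given by
conjugation over $E$, the form $\pair\cdot\cdot$ and the map $\mlog$ are all
described by polynomials of bounded degree. We treat the coefficients of
these polynomials as parameters.

We call a function that arises below \term{motivic} if it is a complex linear
combination of at most $N$ functions $\mathsf F_{F,\psi}(b,\cdot)$, where
$\mathsf F$ is a motivic exponential function depending only on $n$, and $b$
is a tuple of parameters. Finitely many functions $\mathsf F$ can be merged
into one by means of an extra parameter. So a bounded number of sums,
products and absolutely convergent integrations produces motivic functions
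from motivic functions.

\subsection{Characters on the whole group: the statements}
The character $\Theta_\pi$ is a locally constant function on the regular
semisimple set, in any characteristic \cite[Proposition 13.1]{AK}. Write
$T\reg$ for the set of regular elements of a maximal torus $T$.

\begin{definition}\label{def:chamber}
Two elements $\gamma,\gamma'\in T\reg$ lie in the same \term{chamber} if, for
each root $\alpha$:
\begin{enumerate}
\item the numbers $\ord\alpha(\gamma)$ and $\ord\alpha(\gamma')$ are both
positive, both zero, or both negative;
\item if $\alpha(\gamma)-1$ or $\alpha(\gamma')-1$ has positive valuation,
then $\ord(\alpha(\gamma)-\alpha(\gamma'))>\ord(\alpha(\gamma)-1)$.
\end{enumerate}
\end{definition}

Thus the leading term of $\alpha(\gamma)-1$ takes the place of the sign of a
real number. Chambers do not depend on a representation.

\begin{theorem}\label{thm:chambers}
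For each $n$ there are integers $p_0$ and $N$ with the following property.
Let $F$ be a non-Archimedean local field of residual characteristic $p>p_0$,
let $G$ be a connected reductive $F$-group of absolute rank $n$, let $\pi$ be
an irreducible, smooth, complex representation of $G$, and let $T$ be a
maximal torus. Then there is a set $\Xi(\pi,T)$ of at most $N$
quasi-characters of $T$ such that:
\begin{enumerate}
\item on each chamber of $T\reg$, the character $\Theta_\pi$ is a linear
combination of the elements of $\Xi(\pi,T)$;
\item each element of $\Xi(\pi,T)$ agrees on $T_{0+}$ with an element of the
$W$-orbit $S(\pi)_T$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:motivic}
One can choose $p_0$, $N$ and the sets $\Xi(\pi,T)$ in Theorem
\ref{thm:chambers}, and a motivic exponential function $\mathsf F$ depending
only on $n$, so that the following holds. For all $F$, $G$, $\pi$ and $T$ as
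above, there are $a_1,\dots,a_N\in\C$, quasi-characters
$\xi_1,\dots,\xi_N\in\Xi(\pi,T)$, and tuples of parameters $b_1,\dots,b_N$,
such that
\[
\Theta_\pi(\gamma)=\sum_{i=1}^Na_i\,\xi_i(\gamma)\,
\mathsf F_{F,\psi}(b_i,\gamma)
\qquad\text{for all $\gamma\in T\reg$.}
\]
\end{theorem}

\begin{remark}
By \S\ref{sub:groups}(d), a bounded number of tori accounts for all regular
semisimple elements of $G$. The case in which $G$ is a torus shows that the
factors $\xi_i$ have to be present.
\end{remark}

The two theorems are proved in \S\ref{sub:proofs}.

\section{Distributions and wave packets}

In this section and the next, $L$ is a full subgroup of $G$.

\subsection{Descent on the Fourier side}\label{sub:Q}
Let $\Gamma\in\fl$ be good of depth $-r$, with $r\ge1$. Put $L'=C_L(\Gamma)$,
and let $\fq$ be the orthogonal complement of $\fl'$ in $\fl$. Put
\[
\UU'(\Gamma)=\Gamma+\fl'_{(-r)+},\qquad\UU(\Gamma)=\Ad(L)\,\UU'(\Gamma).
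\]
Given an invariant distribution $\tau$ on $\fl$, define $\sigma$ by
$\sigma(\hat f)=\tau(f)$. We define an $L'$-invariant distribution $\tau'$ on
$\fl'$ by $\tau'(f')=\sigma_{L'}(\hat f'\,\one_{\UU'(\Gamma)})$.

Let $x\in\BB(L')$. A function $f'$ on $\fl'_{x,0+}$ is
\term{$\Gamma$-adapted} at $x$ if
\[
f'(Y+V)=f'(Y)\,\psi(-\pair\Gamma V)\qquad\text{for all $V\in\fl'_{x,r}$.}
\]
This says that $\hat f'$ is supported in $\Gamma+\fl'_{x,(-r)+}$. If
$(\Gamma,\phi)$ is a generic pair, it also says that $\phi f'$ is invariant
under $L'_{x,r}$.

\begin{lemma}\label{lem:Q}
Let $0<d<r$ and $x\in\BB(L')$.
\begin{enumerate}
\item If $f'$ is $\Gamma$-adapted at $x$ and supported in $\fl'_{x,d}$, and
$d\le m\le(r+d)/2$, then $\tau(f'\otimes\one_{\fq_{x,m}})=\tau'(f')$ for all
invariant $\tau$.
\item If $f$ is supported in $\fl_{x,d}$, and $\hat f$ in
$\Gamma+\fl_{x,(-r)+}$, then $f\sim f'\otimes\one_{\fq_{x,d}}$ for some $f'$
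as in {\rm(1)}.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform of $\one_{\fq_{x,d}}$ is the uniform probability
density on $\fq_{x,(-d)+}$. So (1) for $m=d$ is \eqref{eq:mean}, applied to
$\sigma$.

For general $m$, it is enough to show that
$f_Z=f'\otimes\one_{Z+\fq_{x,t+}}$ is equivalent to $0$ whenever
$d\le t<(r+d)/2$ and $Z\in\fq_{x,t}\setminus\fq_{x,t+}$. Let
$U\in\fq_{x,r-t}$, $Y'\in\fl'_{x,d}$ and $Z_1\in Z+\fq_{x,t+}$. Since
$2(r-t)+d>r$, we have
\[
\Ad(\mexp U)(Y'+Z_1)\equiv Y'+Z_1+[U,Y']+[U,Z]\pmod{\fl_{x,r+}}.
\]
Here $[U,Y']\in\fq_{x,t+}$ and $[U,Z]\in\fl_{x,r}$. So conjugation by
$\mexp U$ multiplies $f_Z$ by $\psi(-\pair{[\Gamma,U]}Z)$. As $\ad\Gamma$
maps $\fq_{x,r-t}$ onto $\fq_{x,-t}$, this scalar is different from $1$ for
some $U$.

For (2), write $f$ as a linear combination of the functions
$\psi(-\pair X\cdot)\one_{\fl_{x,d}}$ with $X\in\Gamma+\fl_{x,(-r)+}$. By
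Lemma \ref{lem:descent}(2), each $X$ is $L_{x,0+}$-conjugate to an element of
$\Gamma+\fl'_{x,(-r)+}$.
\end{proof}

We write $Qf'$ for any of the functions $f'\otimes\one_{\fq_{x,m}}$ in (1).
The lemma shows that \emph{$Q$ preserves linear relations modulo equivalence,
even between functions adapted at different points}. When $2m>r$, the set
$\mexp(\fq_{x,m}+\fl_{x,r+})$ is Yu's group $(L',L)_{x,(r+,m)}$. For
$g\in L'_{x,0+}$, the map $D_g$ of Lemma \ref{lem:log} commutes with $Z(L')$,
so it preserves $\fq_{x,m}$. Hence, on the group,
\begin{equation}\label{eq:Qgroup}
(f'\otimes\one_{\fq_{x,m}})(gj)=f'(g)
\qquad\bigl(g\in L'_{x,0+},\ j\in(L',L)_{x,(r+,m)}\bigr),
\end{equation}
and this function vanishes elsewhere.

\subsection{Wave packets}
For integers $0\le s<R$, let $\CC_x^L(s,R)$ be the space of functions on
$L_{x,s+}/L_{x,R}$.

\begin{definition}\label{def:packet}
Fix an integer $s\ge0$. We define \term{wave packets} of \term{scale} $s$ on
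$L$ at a point $x$ by recursion on their \term{depth}, an integer $r\ge s$.
\begin{enumerate}
\item The wave packets of depth $s$ are the elements of $\CC^L_x(s,s+1)$.
\item Let $(\Gamma,\phi)$ be a generic pair of depth $r>s$, with
$\Gamma\in\fl$ and $x\in\BB(L')$. Let $f'$ be a wave packet of scale $s$ on
$L'$ at $x$, of depth less than $r$. Then
\[
Q(\phi^{-1}f')=(\phi^{-1}f')\otimes\one_{\fq_{x,((r+s)/2)+}}
\]
is a wave packet of depth $r$, with \term{leading element} $\Gamma$.
\end{enumerate}
\end{definition}

Thus a wave packet is built from a function $f_0\in\CC_x^{L^0}(s,s+1)$ on a
twisted Levi subgroup $L^0$ of $L$, and from generic pairs
$(\Gamma_i,\phi_i)$ of increasing depths. Its \term{frequency} is the wild
character $\theta=\prod_i\phi_i$ of $L^0$. It \term{belongs to} a spectrum
$S$ if $\theta$ agrees on $T(E)_{s+}$ with an element of $S_T$, for one, and
hence every, maximal torus $T\subseteq L^0$.

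Let $f$ be a wave packet of depth $r$ and frequency $\theta$. The definition
and \eqref{eq:Qgroup} give
\begin{gather}
\operatorname{supp}\hat f\subseteq\Gamma+\fl_{x,(-r)+}\ \text{ if $r>s$,}
\qquad
\operatorname{supp}\hat f\subseteq\fl_{x,(-s-1)+}\ \text{ if $r=s$,}
\label{eq:support}\\
f(zg)=\theta(z)^{-1}f(g)\qquad\text{for all $z\in Z(L)^\circ_{s+}$.}
\label{eq:central}
\end{gather}

To show that there are enough wave packets, we move in the building. Call
$y\in\BB(L)$ \term{rational} if the affine roots of $L$ over $E$ take values
in $\Z_{(p)}$ at $y$.

\begin{lemma}\label{lem:move}
Let $y$ be rational, and let $d,\rho\in\Z_{(p)}$ with $d\notin\Z$. Suppose
that $Y\in\fl_{y,d}$ and $X\in\fl_{y,-\rho}$ satisfy
$[X,Y]\in\fl_{y,(d-\rho)+}$. Then there are an element $\Gamma\in\fl$, which
is $0$ or good of depth $-\rho$, and a point $y'\in\BB(C_L(\Gamma))$, such
that
\[
Y+\fl_{y,d+}\subseteq\fl_{y',d},\qquad
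X+\fl_{y,(-\rho)+}\subseteq\Gamma+\fl_{y',(-\rho)+}.
\]
\end{lemma}

\begin{proof}
We may move $X$ and $Y$ within their cosets. Take $X$ regular semisimple,
with Cartan subalgebra $\ft$. Then $X=\Gamma+X_1$, where
$X_1\in\ft_{(-\rho)+}$ and $\Gamma$ is $0$ or good of depth $-\rho$. Put
$L'=C_L(\Gamma)$. By Lemma \ref{lem:descent}(1), $y\in\BB(L')$, and the
component of $Y$ orthogonal to $\fl'$ lies in $\fl_{y,d+}$. So we may take
$Y$ to be a regular semisimple element of $\fl'$. Since $d\notin\Z$, we then
have $Y\in\fl'_{d+}$.

Choose a finite, tame, Galois extension $E'/F$ containing $E$, over which $y$
is hyperspecial, and whose value group contains $d$ and $\rho$. Rescale $Y$
and $X_1$ by scalars of valuations $-d$ and $\rho$, and reduce at $y$. We
obtain two commuting nilpotent elements of the Lie algebra of a reductive
group over the residue field. After an unramified extension of $E'$, they lie
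in the nilradical of one Borel subalgebra. Indeed, this is a first-order
statement for each root datum, and it is true over algebraically closed
fields of characteristic $0$, hence of characteristic $p>p_0$.

It follows that there are points $y_1\in\BB(L',E')$ with
$Y\in\fl'(E')_{y_1,d+}$ and $X_1\in\fl'(E')_{y_1,(-\rho)+}$. The depth of a
fixed element is a concave, continuous function on the building. So the
circumcentre of the Galois orbit of such a point has the same property, and
we may take $y_1\in\BB(L')$. By concavity again, any point $y'\ne y$ of the
segment $[y,y_1]$ that is close enough to $y$ is as required.
\end{proof}

\begin{proposition}\label{prop:span}
Every $f\in\CC^L_x(s,R)$ is equivalent to a linear combination of wave
packets of scale $s$ and depth less than $R$. In particular, the wave packets
of scale $s$ span $C_c^\infty(L_{s+})$ modulo equivalence.
\end{proposition}

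\begin{proof}
We use induction on $R$, for all $L$ at once. Choose $d\in\Z_{(p)}$ with
$s<d<s+1$ and $\fl_{x,d}=\fl_{x,s+}$. Write $C(y,\rho)$ for the space of
functions on $\fl_{y,d}/\fl_{y,\rho+}$. Then $f\in C(x,\rho)$ for some $\rho$
with $d\le\rho<R$. We treat all spaces $C(y,\rho)$ with $\rho$ in this range.

We first make the set of relevant $\rho$ discrete. Suppose that $y\in\BB(T)$.
Let $\chi$ run over the affine roots over $E$ and the constant integer
functions. Consider the set of $(y_1,\rho_1)\in\BB(T)\times\R$ such that
\[
\rho_1\ge d,\qquad\chi(y_1)\ge d\ \text{ if }\chi(y)\ge d,\qquad
\chi(y_1)\le\rho_1\ \text{ if }\chi(y)\le\rho.
\]
It contains $(y,\rho)$, and $C(y,\rho)\subseteq C(y_1,\rho_1)$ for each of
its points. Modulo central directions it is a polyhedron, on which $\rho_1$
attains its minimum at a vertex. The subspace $\BB(T)$ of the apartment over
$E$ is defined by equalities between affine roots. By Cramer's rule, the
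coordinates of the vertex have denominators dividing a bounded multiple of
the denominator of $d$. So we may assume that $y$ is rational and that $\rho$
lies in a fixed discrete subset of $\Z_{(p)}$, and argue by induction on
$\rho$.

If $\rho=d$, then $C(y,\rho)\subseteq\CC^L_y(s,s+1)$, and we are done. Let
$\rho>d$. We may assume that $f$ is supported in one coset $Y+\fl_{y,d+}$,
and $\hat f$ in one coset $X+\fl_{y,(-\rho)+}$, where $Y\in\fl_{y,d}$ and
$X\in\fl_{y,-\rho}$. For $U\in\fl_{y,\rho-d}$, conjugation by $\mexp U$
multiplies $f$ by $\psi(-\pair X{[U,Y]})$. Hence $f\sim0$ unless
$[X,Y]\in\fl_{y,(d-\rho)+}$. In that case, take $\Gamma$ and $y'$ from Lemma
\ref{lem:move}.

If $\Gamma=0$, then $f\in C(y',\rho')$ for some $\rho'<\rho$, and the
induction on $\rho$ applies. Otherwise $\rho$ is an integer $r$, with
$s<r<R$. Choose a generic pair $(\Gamma,\phi)$. By Lemma \ref{lem:Q}(2),
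$f\sim Q(\phi^{-1}f')$ with $f'\in\CC^{L'}_{y'}(s,r)$, and the induction on
$R$ applies to $f'$.
\end{proof}

Call a wave packet of scale $0$ \term{special} if $f_0$ is the characteristic
function of a coset $uL^0_{y,0+}$, where $y$ lies over a vertex of the
reduced building of $L^0$, and $u\in L^0_{y,0}$ has unipotent reduction. We
take its base point $x$ to be very close to $y$, with $u\in L^0_{x,0+}$.

\begin{corollary}\label{cor:special}
Every wave packet of scale $0$ is equivalent to a linear combination of
special ones with the same frequency. Modulo equivalence, the wave packets of
scale $0$ that belong to $S$ are spanned by at most $N|S|$ special ones.
\end{corollary}

\begin{proof}
Run the preceding proof for $f_0$ on $L^0$, with $d$ small. It shows that
$f_0$ is equivalent to a sum of functions on quotients
$L^0_{y_1,d}/L^0_{y_1,d+}$. By compactness of an alcove, if $d$ is small
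enough then every $y_1$ admits a vertex $y$ with
$L^0_{y,0+}\subseteq L^0_{y_1,d+}$ and $L^0_{y_1,d}\subseteq L^0_{y,0}$. This
gives the first assertion. A wave packet is determined by $L^0$, $\theta$,
$x$ and $f_0$. By \S\ref{sub:groups}(d), there are at most $N|S|$ conjugacy
classes of pairs $(L^0,\theta)$ to consider. For each, the numbers of orbits
of vertices $y$ and of unipotent classes in $L^0_{y,0}/L^0_{y,0+}$ are
bounded.
\end{proof}

\subsection{The two descents commute}
Let $s\ge1$, let $\gamma_0\in L$ be $s$-good, and put
$H=C_L(\gamma_0)^\circ$.

\begin{lemma}\label{lem:square}
Let $\Gamma\in\fh$ be good of depth $-r$, with $r>s$. Put $L'=C_L(\Gamma)$
and $H'=C_H(\Gamma)$. Let $f$ be a $\Gamma$-adapted function on $H'_{x,s+}$,
where $x\in\BB(H')$. Let $\tilde f$ be the $\Gamma$-adapted function on $L'$
that is supported on $\gamma_0H'_{x,s+}L'_{x,r}$ and satisfies
$\tilde f(\gamma_0h)=f(h)$. Then there is a constant $c\ne0$ such that
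\[
\tau(Q\tilde f)=c\,\tau_{\gamma_0}(Qf)
\]
for all invariant distributions $\tau$ on $\fl$.
\end{lemma}

\begin{proof}
We omit $x$ from the notation for lattices. Put $Y_0=\mlog\gamma_0$ and
$m=(r+s)/2$. There is an orthogonal decomposition
$\fl=\fh'\oplus\fa\oplus\fb\oplus\fc$, with $\fh=\fh'\oplus\fa$ and
$\fl'=\fh'\oplus\fb$. Let $f_1$ be the restriction of $\tilde f$ to
$Y_0+\fh'_{s+}$. By Lemma \ref{lem:Q}(1) with $d=s$, we may take
\[
Q\tilde f=f_1\otimes\one_{\fa_m}\otimes\one_{\fb_r}\otimes\one_{\fc_m}.
\]
By \eqref{eq:Qgroup}, the translate of $Qf$ by $\gamma_0$ may be taken to be
$f_1\otimes\one_{\fa_m}$. Put
\[
A=Y_0+\fh'_{s+}+\fa_m,\qquad B=\fb_{r-s}+\fc_{m-s}.
\]
For $U\in B$ and $Y\in A$, Lemma \ref{lem:log}(3) gives
\begin{equation}\label{eq:expand}
\Ad(\mexp U)Y\equiv Y+[U,Y]+\tfrac12[U_\fc,[U_\fc,Y_0]]\pmod{\fl_{r+}}.
\end{equation}
The last term lies in $\fl_r$. The term $[U,Y]$ lies in $\fh^\perp$, and is
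congruent to $[U,Y_{\fh'}]\in\fb_r+\fc_m$ modulo $\fl_r$.

Choose representatives $U$ for $B/\fh^\perp_{(r-s)+}$. We claim that
$(U,Y)\mapsto\Ad(\mexp U)Y$ induces a bijection
\[
B/\fh^\perp_{(r-s)+}\times A/\fh_{r+}\longrightarrow
(A+\fb_r+\fc_m)/\fl_{r+}.
\]
By Lemma \ref{lem:descent}(1), the two sides have the same size, and the
image modulo $\fl_r$ determines $Y$ modulo $\fh_r$ and $U$ modulo
$\fh^\perp_{r-s}$. Changing $Y$ by $V\in\fh_r$ and $U$ by
$V'\in\fh^\perp_{r-s}$ changes the image by $V+[V',Y_0]$. So the map is
injective, which proves the claim.

By \eqref{eq:mean}, the mean of $\tau$ on the coset $\Ad(\mexp U)Y+\fl_{r+}$
is the mean of $\tau_H$ on $Y+\fh_{r+}$. By \eqref{eq:expand}, the value of
$Q\tilde f$ on that coset is
\[
(f_1\otimes\one_{\fa_m})(Y)\cdot
\psi\bigl(-\tfrac12\pair\Gamma{[U_\fc,[U_\fc,Y_0]]}\bigr).
\]
Summing gives the asserted identity, with $c$ a positive multiple of a
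quadratic Gauss sum on the finite space $\fc_{m-s}/\fc_{(m-s)+}$. The
quadratic form is non-degenerate, because $\ad\Gamma\ad Y_0$ maps $\fc_{m-s}$
onto $\fc_{m-r}=\fc_{-(m-s)}$. Hence $c\neq0$.
\end{proof}

\begin{definition}
An invariant distribution on $L_{s+}$ \term{has spectrum in} $S$ if it
vanishes on all wave packets of scale $s$ that do not belong to $S$.
\end{definition}

\begin{proposition}\label{prop:radial}
If $\tau$ is an invariant distribution on $L_{(s-1)+}$ with spectrum in $S$,
then the distribution $\tau_{\gamma_0}$ on $H_{s+}$ has spectrum in $S$.
\end{proposition}

\begin{proof}
Let $f$ be a wave packet on $H$ of scale $s$, depth $r$ and frequency
$\theta$. We show, by induction on $r$ and for all $L$, that there is a
function $f^+$ with $\tau_{\gamma_0}(f)=\tau(f^+)$ for all invariant $\tau$,
of the following form. It is a linear combination of wave packets on $L$ of
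scale $s-1$ and depth at most $r$, whose frequencies, restricted to depth
$s+$, are $L(E)$-conjugate to $\theta$. This implies the proposition.

If $r=s$, then $\theta=1$ and $f^\sharp\in\CC^L_x(s-1,s+1)$. Apply
\eqref{eq:sharp} and Proposition \ref{prop:span}; the resulting frequencies
have depth at most $s$.

If $r>s$, write $f=Q(\phi^{-1}f')$. Form $f'^\sharp$ on $L'$, invariant under
$L'_{x,r}$. The function that Lemma \ref{lem:square} attaches to
$\phi^{-1}f'$ is $\phi(\gamma_0)\phi^{-1}f'^\sharp$. So $\tau_{\gamma_0}(f)$
is a fixed multiple of $\tau(Q(\phi^{-1}f'^\sharp))$. By \eqref{eq:sharp} and
the inductive hypothesis in $L'$, the function $f'^\sharp$ is equivalent to a
multiple of $f'^+$. Applying $Q(\phi^{-1}\,\cdot\,)$ to the wave packets in
$f'^+$ gives $f^+$.
\end{proof}

\section{Distributions with finite spectrum}

\subsection{The formula on a chamber}
Let $T\subseteq L$ be a maximal torus. For $\gamma\in T_{0+}$ regular in $L$,
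put
\[
T^L(\gamma)=\{t\in T_{0+}:\ord(\alpha(t)-1)>\ord(\alpha(\gamma)-1)
\text{ for all roots $\alpha$ of $L$}\}.
\]

\begin{proposition}\label{prop:chamber}
Let $\tau$ be an invariant distribution on $L_{s+}$ with spectrum in $S$.
Then $\tau$ is a locally constant function on the regular semisimple set. For
regular $\gamma\in T_{s+}$, the function $t\mapsto\tau(\gamma t)$ on
$T^L(\gamma)\cap T_{s+}$ is a linear combination of the elements of $S_T$.
\end{proposition}

\begin{proof}
Decompose $\tau$ into eigendistributions $\tau_\omega$ for the compact group
$Z=Z(L)^\circ_{s+}$. By \eqref{eq:central}, $\tau_\omega$ has spectrum in
$\{\lambda\in S:\lambda|_Z=\omega\}$. By Proposition \ref{prop:span}, it
vanishes if this set is empty. So we may assume that $\tau$, and all elements
of $S$, transform under $Z$ by one character $\omega$. This settles the case
$L=T$.

If $L\ne T$, we use induction on $\max_\alpha\ord(\alpha(\gamma)-1)-s$. Write
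$\gamma=\gamma_0\gamma_1$, where $\gamma_0\in T$ is $(s+1)$-good and
$\gamma_1\in T_{(s+1)+}$, and put $H=C_L(\gamma_0)^\circ$. By Proposition
\ref{prop:radial} and induction, $\tau(\gamma t)=\tau_{\gamma_0}(\gamma_1t)$
is a linear combination of the elements of $S_T$, for
$t\in T^H(\gamma_1)\cap T_{(s+1)+}$. By \S\ref{sub:groups}(c),
\[
T^L(\gamma)\cap T_{s+}=Z\cdot\bigl(T^H(\gamma_1)\cap T_{(s+1)+}\bigr).
\]
Both sides of the identity transform under $Z$ by $\omega$, so it holds on
the whole of this group.
\end{proof}

\subsection{Fourier transforms of orbital integrals}
For $X\in\fl$, write $\mu^L_X$ for the orbital integral at $X$. For regular
$X$ in a fixed Cartan subalgebra $\ft$, we use a fixed measure on $L/T$. We
need three known facts.
\begin{itemize}
\item For every $X$, the Fourier transform $\hat\mu^L_X$ is a locally
integrable function. This is in \cite{HC99} for characteristic $0$, and in
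\cite{CGH2} for large positive characteristic.
\item For two Cartan subalgebras, the function $(X,Y)\mapsto\hat\mu^L_X(Y)$
on the product of their regular sets is motivic \cite[\S5]{CGH2}; see also
\cite[\S5.3]{CGH3}.
\item If all regular semisimple orbital integrals of $f$ vanish, then
$f\sim0$.
\end{itemize}
The last fact is in \cite{HC99} for characteristic $0$, and in general
follows from the first. Indeed, the Weyl integration formula gives
$\hat\mu^L_X(f)=0$ for all $X$. Thus all orbital integrals of $\hat f$
vanish. Orbital integrals converge, and each fibre of the adjoint quotient
contains finitely many orbits \cite{mcninch}. So $\hat f\sim0$, by the
localization principle \cite[\S1.4]{bernstein}.

For an integer $r\ge0$, let $\DD_r$ be the space of invariant distributions
on $L_{0+}$ that vanish on the wave packets of scale $0$ and depth greater
than $r$.

\begin{lemma}\label{lem:Dr}
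The space $\DD_r$ is finite-dimensional, and is spanned by the restrictions
to $\fl_{0+}$ of the $\hat\mu^L_X$ with $X\in\fl_{-r}$ regular semisimple. In
particular, its elements are locally integrable functions. The dimension of
$\DD_0$ is bounded.
\end{lemma}

\begin{proof}
Let $I_r$ be the span, modulo equivalence, of the wave packets of scale $0$
and depth at most $r$. By Corollary \ref{cor:special}, its dimension is
finite, and is bounded if $r=0$. By Proposition \ref{prop:span}, $\DD_r$
embeds in the dual of $I_r$. Let $X$ be regular semisimple. By
\eqref{eq:support}, $\hat\mu^L_X$ lies in $\DD_r$ if $X\in\fl_{-r}$, and
vanishes on $I_r$ otherwise. By the third fact above, those of the first kind
separate the points of $I_r$, so they span its dual.
\end{proof}

\subsection{The kernel of descent on the Fourier side}
Let $\Gamma$, $r$ and $L'$ be as in \S\ref{sub:Q}. Given
$f\in C_c^\infty(\fl)$, Lemma \ref{lem:descent}(3) and integration over
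$L/L'$ provide $Rf\in C_c^\infty(\fl')$, unique up to equivalence, such that
$\widehat{Rf}$ is supported in $\UU'(\Gamma)$ and
\begin{equation}\label{eq:R}
\sigma(\hat f\,\one_{\UU(\Gamma)})=\sigma_{L'}(\widehat{Rf})=\tau'(Rf)
\end{equation}
for all invariant $\tau$. For regular $X\in\UU'(\Gamma)$, the orbital
integral $\mu^{L'}_X(\widehat{Rf})$ is $\mu^L_X(\hat f)$, up to a constant
that comes from the measures. By Lemma \ref{lem:Q}(1), $RQf'\sim f'$.

By an \term{inner isomorphism} between maximal tori $T$ and $T'$ of $L$, we
mean an isomorphism $\iota:T_E\to T'_E$ given by conjugation in $L(E)$. There
are at most $|W|$ of these.

\begin{lemma}\label{lem:local}
Let $\gamma\in T_{0+}$ be regular in $L$, and let $f$ be supported in a
sufficiently small neighbourhood of $\gamma$. Then $Rf$ is equivalent to a
function supported in $L'_{0+}$. Its orbital integral at a regular element
$\gamma'\in T'_{0+}$ vanishes unless $\gamma'\in\iota(\gamma)T'(E)_r$ for
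some inner isomorphism $\iota$.
\end{lemma}

\begin{proof}
Write $\gamma\in\delta T_r$, where $\delta=\gamma_1\cdots\gamma_{r-1}$ and
$\gamma_s\in T$ is $s$-good. Put $H_0=L$,
$H_s=C_{H_{s-1}}(\gamma_s)^\circ$, and $H=H_{r-1}$. Descending $r-1$ times
gives, for each invariant $\tau$, a distribution $\tau_\delta$ on
$H_{(r-1)+}$. There is $f_*\in C_c^\infty(H_{(r-1)+})$ with
$\tau(f)=\tau_\delta(f_*)$ for all $\tau$. By Proposition \ref{prop:span}, it
is enough to prove the conclusions for any $f$ that is related in this way to
a wave packet $f_*$ of scale $r-1$, at a point $x\in\BB(H)$.

If $f_*$ has depth $r-1$, then by \eqref{eq:sharp} we may take $f$ invariant
under $L_{x,r}$. So $\hat f$ vanishes on $\UU(\Gamma)$, and $Rf\sim0$.

Otherwise, let $\Gamma_1$ be the leading element of $f_*$; its depth is at
most $-r$. Applying Lemma \ref{lem:square} for $s=r-1,\dots,1$, we find that
$f\sim Qf'$. Here $Q$ is taken relative to $\Gamma_1$, and $f'$ is a
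$\Gamma_1$-adapted function on $C_L(\Gamma_1)$ supported in $\delta L_{x,r}$.
If $\UU(\Gamma_1)\ne\UU(\Gamma)$, then $Rf\sim0$. If the two sets are equal,
then an $L$-conjugate of $\Gamma_1$ has centralizer $L'$ and is congruent to
$\Gamma$ modulo depth $(-r)+$. The corresponding conjugate of $f'$ is
$\Gamma$-adapted, and is equivalent to $Rf$.

Finally, by Lemma \ref{lem:descent}(2), every element of $\delta L_{x,r}$ is
conjugate to an element of $\delta H_{x,r}$. Since $\delta$ is central in
$H$, the regular elements of this set are related to $\gamma$ as in the
statement.
\end{proof}

\subsection{Separating the multiplicative characters}

\begin{proposition}\label{prop:motivic}
Let $\tau$ be an invariant distribution on $L_{0+}$ with spectrum in $S$,
where $|S|\le|W|$. For each maximal torus $T\subseteq L$, there are motivic
functions $c_\lambda$ such that
\[
\tau(\gamma)=\sum_{\lambda\in S_T}\lambda(\gamma)\,c_\lambda(\gamma)
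\qquad\text{for all $\gamma\in T_{0+}$ regular in $L$.}
\]
Moreover, each $|c_\lambda|$ is at most the restriction of a locally
integrable, invariant function on $L_{0+}$.
\end{proposition}

\begin{proof}
We use induction on $|S|$ and, for fixed $|S|$, on the largest depth $r$ of
an element of $S$. A step that lowers $|S|$ will involve a bounded number of
operations on motivic functions. A step that keeps $|S|$ fixed will involve
none. This gives the uniformity required by \S\ref{sub:motivic}. If $S$ is
empty, then $\tau=0$. If $r=0$, then Lemma \ref{lem:Dr} applies. Let $r\ge1$.

\smallskip
{\sl Step 1: leading terms.}
Let $\UU(\Gamma_1),\dots,\UU(\Gamma_m)$ be the distinct sets attached to the
leading elements of the wave packets of scale $0$ and depth $r$ that belong
to $S$. Their number is bounded, by \S\ref{sub:groups}(d). For
$f\in C_c^\infty(\fl_{0+})$,
\begin{equation}\label{eq:split}
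\tau(f)=\sigma(\hat f\,\one_{\fl_{(-r)+}})
+\sum_{j=1}^m\sigma(\hat f\,\one_{\UU(\Gamma_j)}),
\end{equation}
as one checks on wave packets, using \eqref{eq:support}. The first term has
spectrum in the set of elements of $S$ of depth less than $r$, and induction
applies to it.

Fix $\Gamma=\Gamma_j$ and a generic pair $(\Gamma,\phi)$. Let
$\tau_\Gamma\in\DD_r$ be the corresponding term, so that
$\tau_\Gamma(f)=\tau'(Rf)$. Put $\tau_1=\phi^{-1}\tau'$ on $L'_{0+}$. Let
$f'$ be a wave packet of scale $0$ on $L'$. If its depth is at least $r$,
then the Fourier transform of $\phi^{-1}f'$ vanishes on $\UU'(\Gamma)$, so
$\tau_1(f')=0$. Otherwise, $\tau_1(f')=\tau(Q(\phi^{-1}f'))$. Hence $\tau_1$
has spectrum in
\[
S_1=\{\lambda\phi^{-1}:\lambda\in S,\ \lambda\phi^{-1}
\text{ has depth less than }r\}.
\]

Suppose that $|S_1|=|S|$. Then all elements of $S$ have leading term
$\Gamma$, so $\Gamma$ is central in $\fl$, and $\tau=\tau_\Gamma=\phi\tau_1$.
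The functions $c_\lambda$ for $\tau$ are those for $\tau_1$. So we may assume
that $|S_1|<|S|$, and that $\tau_1=\sum_\nu\nu c_\nu$ on each maximal torus
of $L'$, as in the statement.

\smallskip
{\sl Step 2: the kernel.}
Let $\gamma\in T_{0+}$ be regular, and $Y=\mlog\gamma$. Let $f$ be a
probability density supported so near $\gamma$ that Lemma \ref{lem:local}
applies, and that all elements of $\DD_r$ are constant on its support. Then
$\tau_\Gamma(\gamma)=\tau'(Rf)$, and $\mu^L_X(\hat f)=\hat\mu^L_X(Y)$ for
regular $X\in\UU'(\Gamma)$. For regular $Y'\in\fl'$, put
$\KK(Y,Y')=\mu^{L'}_{Y'}(Rf)$.

Let $T'$ and $T''$ run over representatives for the conjugacy classes of
maximal tori in $L'$, and let $D'$ be the Weyl discriminant of $\fl'$.
Fourier inversion and the Weyl integration formula give
\begin{align}
\KK(Y,Y')&=\sum_{T''}a_{T''}\int_{\Gamma+\ft''_{(-r)+}}
\hat\mu^L_X(Y)\,\hat\mu^{L'}_{Y'}(-X)\,|D'(X)|\,dX,\label{eq:kernel}\\
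\tau_\Gamma(\gamma)&=\sum_{T'}b_{T'}\int_{\ft'_{0+}}
(\phi\tau_1)(\mexp Y')\,\KK(Y,Y')\,|D'(Y')|\,dY',\label{eq:value}
\end{align}
with constants $a_{T''}$ and $b_{T'}$. The integrals converge absolutely,
because $\hat\mu^{L'}_{Y'}$ and $\tau_1$ are locally integrable. By
\eqref{eq:kernel}, $\KK$ is motivic on $\ft_{0+}\times\ft'_{0+}$. Let
$(\eta_l)$ be a basis of $\DD_r$, and $(f_l)$ a dual family of test
functions. Then $\hat\mu^L_X(Y)=\sum_l\eta_l(Y)\mu^L_X(\hat f_l)$, and so
\begin{equation}\label{eq:finite rank}
\KK(Y,Y')=\sum_l\eta_l(Y)\,\mu^{L'}_{Y'}(Rf_l).
\end{equation}

\smallskip
{\sl Step 3: removing the characters from the integral.}
Fix $T'$, and list the inner isomorphisms from $T$ to $T'$ as
$\iota_1,\iota_2,\dots$. Let $A_i(Y)$ be the set of $Y'\in\ft'_{0+}$ for
which $i$ is the least index with $Y'-\iota_iY\in\ft'(E)_r$. These sets form
a definable family. By Lemma \ref{lem:local}, $\KK(Y,\cdot)$ vanishes outside
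their union. Each $\nu\in(S_1)_{T'}$ has depth less than $r$, and $\phi$ is
represented by $\Gamma$ at depth $r$. Therefore
\[
(\phi\nu)(\mexp Y')=(\phi\nu)(\iota_i\gamma)\,\psi\pair\Gamma{Y'-\iota_iY}
\qquad\text{for $Y'\in A_i(Y)$.}
\]
So \eqref{eq:value} becomes
\[
\tau_\Gamma(\gamma)=\sum_{T',i,\nu}(\phi\nu)(\iota_i\gamma)\;b_{T'}
\int_{A_i(Y)}\psi\pair\Gamma{Y'-\iota_iY}\,c_\nu(\mexp Y')\,
\KK(Y,Y')\,|D'(Y')|\,dY'.
\]
By \eqref{eq:finite rank} and the inductive bound on $c_\nu$, each of these
integrals converges absolutely, and is at most a constant times
$\sum_l|\eta_l(Y)|$. Each is therefore motivic, and satisfies the required
bound. Since $(\phi\nu)\circ\iota_i\in S_T$, the proof is complete.
\end{proof}

\section{Characters away from the identity}

Let $(\pi,V)$ be an irreducible, smooth representation of $G$, and let $H$ be
a full subgroup. Let $Z_H$ be the group of $z\in Z(H)$ such that
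$\ord\alpha(z)=0$ for all roots $\alpha$ of $G$. Let $Z_H\reg$ be the subset
on which $\ord(\alpha(z)-1)=0$ for all $\alpha$ that are not roots of $H$.
For $z\in Z_H\reg$, the map $(g,h)\mapsto gzhg^{-1}$ is submersive on
$G\times H_{0+}$. So
\[
\tau_z(h)=\Theta_\pi(zh)
\]
is a well-defined invariant distribution on $H_{0+}$. Everything in
\S\S\ref{sub:traces}--\ref{sub:tame} also applies with $G$ replaced by a Levi
subgroup.

\subsection{Wave packets and traces}\label{sub:traces}
We use the notation of \S\ref{sub:yu}. Write $V_y$ for the subspace of $V$ on
which $K_y$ acts by $\theta$, and $e_y$ for the projection onto it.

\begin{lemma}\label{lem:trace}
Let $f$ be a special wave packet on $H$, with frequency $\theta$ and data
$y,u$. There is a linear combination of the functions
$z\mapsto\tr(\pi(zh)\mid V_y)$, with $h\in u(J_y\cap H)$, that equals
$\tau_z(f)$ for all $z\in Z_H\reg$.
\end{lemma}

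\begin{proof}
By \eqref{eq:Qgroup}, $f$ is supported in $K_x\cap H$, and equals
$\theta^{-1}$ on its support. Since $x$ is close to $y$, this support is a
union of cosets $h(K_y\cap H)$ with $h\in u(J_y\cap H)$.

Fix such an $h$, and consider the map $K_y\times(K_y\cap H)\to zhK_y$ given
by $(g,g')\mapsto gzhg'g^{-1}$. Filter $K_y$ by the groups $K_y\cap G_{y,t}$.
On each quotient, $\Ad(h)$ is unipotent, so $\Ad(zh)-1$ is invertible on the
part orthogonal to $\fh$. By successive approximation, the map carries
uniform measure to uniform measure. As $zh$ normalizes $(K_y,\theta)$, the
function $zhg\mapsto\theta(g)^{-1}$ on $zhK_y$ is invariant under conjugation
by $K_y$. Hence the mean of $\tau_z(hg')\theta(g')^{-1}$ over $K_y\cap H$
equals the mean of $\Theta_\pi(zhg)\theta(g)^{-1}$ over $K_y$. The latter is
$\tr(\pi(zh)\mid V_y)$.
\end{proof}

Taking $H=G$ and $z=1$, and noting that $\Theta_\pi$ does not vanish on
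$G_{0+}$, we see again that $\pi$ contains some $(K_y,\theta)$. Together with
Corollary \ref{cor:special}, the lemma gives the following.

\begin{corollary}\label{cor:spectrum}
For every $z\in Z_H\reg$, the distribution $\tau_z$ has spectrum in $S(\pi)$.
\end{corollary}

\subsection{The dependence on the tame part}\label{sub:tame}
Fix $(G_\theta,\theta)$. For $y\in\BB(G_\theta)$, let $\mathsf G_y$ be the
reductive quotient of $G_\theta$ at $y$. We have $V_y=\kappa_y\otimes\rho_y$,
where $\rho_y$ is a finite-dimensional representation of
$\GG_y/(G_\theta)_{y,0+}$. This group contains $\mathsf G_y(k)$.

Fix an apartment $\BB(T_0)$ of $G_\theta$, where $T_0$ is a maximally split,
maximally unramified maximal torus. Its reduction $\mathsf T$ is a maximal
torus of $\mathsf G_y$ for all $y\in\BB(T_0)$. Let $W_0$ be the group of
automorphisms of $\mathsf T$ induced by the normalizer of $T_0$ in
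$G_\theta$, over a maximal unramified extension of $F$. It has order at most
$|W|$, and contains the Weyl group of each $\mathsf G_y$.

By \cite[\S\S5--7]{DL}, an irreducible representation of $\mathsf G_y(k)$
determines a geometric conjugacy class of pairs $(\mathsf T',\chi')$, that
is, a Weyl group orbit of elements $v\in X^*(\mathsf T)\otimes\Q/\Z$. We call
the $W_0$-orbit of $2v$ its \term{label}. The label is unchanged under
twisting by a quadratic character, and under passing to a constituent of a
Harish-Chandra restriction. The factor $2$ allows us to ignore the sign
characters studied in \cite{FKS}. The use of idempotents along a geodesic in
the next proof comes from \cite{MS1}.

\begin{lemma}\label{lem:label}
For $y\in\BB(T_0)$, all irreducible constituents of the restriction of
$\rho_y$ to $\mathsf G_y(k)$ have the same label.
\end{lemma}

\begin{proof}
Decompose $V_y=\bigoplus_cV_y[c]$ according to labels. We begin with a
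remark. If two extensions of one Heisenberg representation have characters
with values in $\Q(\mu_{p^\infty})$, then the linear character by which they
differ has values in $\pm\mu_{p^\infty}$. If this linear character factors
through the $k$-points of a parabolic subgroup of a reductive $k$-group, then
its order is prime to $p$, so it is at most $2$.

Let $y_1\in\BB(T_0)$ be sufficiently close to $y_0\in\BB(T_0)$. Then
$(G_\theta)_{y_1,0}/(G_\theta)_{y_0,0+}$ is $\mathsf P(k)$ for a parabolic
subgroup $\mathsf P$ of $\mathsf G_{y_0}$, with unipotent radical
$\mathsf N$, say. Put $K^\flat=K_{y_1}\cap J_{y_0}$ and
$J^\flat=J_{y_1}\cap J_{y_0}$. Then
\[
K_{y_1}=(G_\theta)_{y_1,0+}K^\flat,\qquad
J_{y_1}=(G_\theta)_{y_1,0+}J^\flat.
\]
The images of $K^\flat$ and $J^\flat$ in $\VV_{y_0}$ are the sums of the root
spaces with $\alpha(y_1-y_0)>0$ and $\alpha(y_1-y_0)\ge0$. So the first is
isotropic, and the second is its orthogonal complement.

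The $\theta$-eigenspace $\kappa^\flat$ of $K^\flat$ in $\kappa_{y_0}$ is
therefore irreducible under $J^\flat$, and is isomorphic to $\kappa_{y_1}$ as
a representation of $J^\flat$. On $(G_\theta)_{y_1,0}J^\flat$ the two differ
by a character $\epsilon$ of $\mathsf P(k)$, and $\epsilon^2=1$ by the
remark. Hence
\[
V_{y_1}=\kappa^\flat\otimes\rho_{y_0}^{\mathsf N(k)},\qquad
\rho_{y_1}=\epsilon\otimes\rho_{y_0}^{\mathsf N(k)}
\quad\text{on $\mathsf G_{y_1}(k)$.}
\]
It follows that $V_{y_1}[c]=V_{y_1}\cap V_{y_0}[c]$. Since $V_{y_0}[c]$ is
stable under $K_{y_1}$, both $e_{y_0}:V_{y_1}\to V_{y_0}$ and
$e_{y_1}:V_{y_0}\to V_{y_1}$ preserve labels.

Now let $y,y'\in\BB(T_0)$ be arbitrary. For $y''\in[y,y']$, the Iwahori
decomposition gives $K_{y''}=(K_{y''}\cap K_y)(K_{y''}\cap K_{y'})$, so that
$e_ye_{y'}=e_ye_{y''}e_{y'}$. Subdividing the segment, we find that
$e_y:V_{y'}\to V_y$ preserves labels.

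Finally, let $0\ne v\in V_y[c]$. Since $\pi$ is irreducible, $V_y$ is spanned
by the vectors $e_y\pi(g)v$. Such a vector vanishes unless $g$ intertwines
$(K_y,\theta)$. By Lemma \ref{lem:intertwine} and the Bruhat decomposition,
$g$ then lies in the double coset, for $(G_\theta)_{y,0}J_y$, of an element
$g_1\in N_{G_\theta}(T_0)$. The group $(G_\theta)_{y,0}J_y$ preserves
$V_y[c]$. By the remark, $\pi(g_1)$ maps $V_y[c]$ to $V_{g_1y}[c]$. So
$e_y\pi(g)v\in V_y[c]$, and $V_y=V_y[c]$.
\end{proof}

\begin{proposition}\label{prop:tame}
There is a set of at most $N$ quasi-characters $\chi$ of $Z_H$, and there are
invariant distributions $\tau_\chi$ on $H_{0+}$ with spectrum in $S(\pi)$,
such that $\tau_z=\sum_\chi\chi(z)\tau_\chi$ for all $z\in Z_H\reg$.
\end{proposition}

\begin{proof}
By Corollaries \ref{cor:special} and \ref{cor:spectrum}, the $\tau_z$ lie in
a space of distributions on which evaluation at a bounded number of special
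wave packets is injective. Fix one of these, with data $\theta,y,u$. By Lemma
\ref{lem:trace}, it is enough to show that the functions
\[
z\longmapsto\tr(\pi(zh)\mid V_y)=\tr\kappa_y(zh)\cdot\tr\rho_y(zu),
\qquad h\in u(J_y\cap H),
\]
on $Z_H\reg$ all lie in the span of a bounded set of quasi-characters of
$Z_H$. Note that $Z_H\subseteq\GG_y$, and that $Z_H$ acts on $\VV_y$ and on
$\mathsf G_y$ through a finite group of order prime to $p$.

\smallskip
{\sl The first factor.}
Write $\VV_y=\VV_H\oplus\VV^\perp$, where $\VV_H$ is the image of
$J_y\cap H$. The element $z$ is trivial on $\VV_H$, and has no eigenvalue $1$
on $\VV^\perp$. The Heisenberg--Weil representation factors accordingly. So
$\tr\kappa_y(zh)$ is the product of a function of $h$, a fixed character of
$z$, and the Weil character of $\Sp(\VV^\perp)$ at $zu$.

At an element $g$ with no eigenvalue $1$, the Weil character depends only on
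$\det(g-1)$ \cite{thomas}. So we may replace $zu$ by $z$. The image of $Z_H$
lies in a maximal torus of $\Sp(\VV^\perp)$. On the elements of this torus
with no eigenvalue $1$, the Weil character is a fixed sign times a quadratic
character \cite[Corollary 4.8.1]{gerardin}. Thus the first factor is a
multiple of one fixed character of $Z_H$.

\smallskip
{\sl The second factor.}
The product of $Z(G)$ and the parahoric subgroup $Z(H)^\circ_0$ has bounded
index in $Z_H$, and $Z(G)$ acts on $\rho_y$ by a character. The group
$Z(H)^\circ_0$ acts through $\mathsf S(k)$, where
$\mathsf S\subseteq\mathsf G=\mathsf G_y$ is the reduction of the maximal
unramified subtorus of $Z(H)^\circ$. So it is enough to find a bounded set of
characters of $\mathsf S(k)$ whose span contains $t\mapsto\tr\rho_y(z_1tu)$,
for every $z_1\in Z_H$, on the set where $z_1t\in Z_H\reg$.

We use the Curtis-type formula for disconnected groups (compare
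\cite[\S2]{DM}), and recall its proof. Let $\mathsf M$ be the centralizer of
$\mathsf S$ in $\mathsf G$. A generic cocharacter of $\mathsf S$ defines a
parabolic subgroup $\mathsf{MU}$ over $\bar k$. Put
\[
\mathsf Y=\{a\in\mathsf G:a^{-1}\Fr(a)\in\mathsf U\},\qquad
\rho^i=\Hom_{\mathsf G(k)}(H^i_c(\mathsf Y),\rho_y),
\]
identifying $\overline\Q_\ell$ with $\C$. Let $g\in\GG_y/(G_\theta)_{y,0+}$
centralize $\mathsf S$, and let $g'\in\mathsf G(k)g$. Then $(g',g)$ acts on
$\mathsf Y$ by $a\mapsto g'ag^{-1}$. Hence $g$ acts on $\rho^i$, and
\[
\sum_i(-1)^i\tr(g\mid\rho^i)=\frac1{|\mathsf G(k)|}
\sum_{g'\in\mathsf G(k)g}\tr\rho_y(g')\,
\tr\bigl((g',g)^{-1}\mid H_c^*(\mathsf Y)\bigr).
\]

Take $g=zu$, with $z\in Z_H\reg$. If $a$ is fixed by the prime-to-$p$ part of
$(g',g)$, then $a^{-1}\Fr(a)\in\mathsf U$ is fixed by $z$. The fixed space of
$z$ in the Lie algebra of $\mathsf G$ comes from $\fh$, so it is centralized
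by $\mathsf S$. Therefore $z$ has no non-trivial fixed point in $\mathsf U$,
and $a\in\mathsf G(k)$. By \cite[Theorem 3.2]{DL}, the last trace above is
the number of $a\in\mathsf G(k)$ with $g'=aga^{-1}$. We obtain
\[
\tr\rho_y(zu)=\sum_i(-1)^i\tr(zu\mid\rho^i).
\]

As $\mathsf S(k)$ commutes with $z_1u$, the required characters are those by
which $\mathsf S(k)$ acts on the $\rho^i$. Let $\chi$ be one of them, acting
on an irreducible $\mathsf M(k)$-constituent of $\rho^i$. This constituent
occurs in a Deligne--Lusztig representation of $\mathsf M(k)$ attached to a
pair $(\mathsf T',\chi')$, where $\chi'$ restricts to $\chi$. By transitivity
and the K\"unneth formula, some constituent of $\rho_y$ occurs in one of the
cohomology groups attached to $(\mathsf T',\chi')$ in $\mathsf G$. By
\cite[Theorem 6.2]{DL}, which concerns individual cohomology groups,
$(\mathsf T',\chi')$ lies in the geometric conjugacy class of that
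constituent. By Lemma \ref{lem:label}, this leaves at most $2^n|W|$
possibilities for $\chi$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:chambers} and \ref{thm:motivic}}
\label{sub:proofs}
We attach to $\gamma\in T\reg$ two subgroups containing $T$. Let $P=MU$ be
the parabolic subgroup whose roots are those with $\ord\alpha(\gamma)\ge0$,
where $M\supseteq T$ is a Levi factor. Let $H\subseteq M$ be the full
subgroup whose roots are those with $\ord(\alpha(\gamma)-1)>0$. The pair
$(H,P)$ is constant on chambers. It divides $T\reg$ into a bounded number of
definable strata. It is enough to treat one stratum, and to take the union of
the resulting sets of quasi-characters.

By \S\ref{sub:groups}(c), there is a unique $u\in(T\cap H\der)_{0+}$ with
$\alpha(u)=\alpha(\gamma)$ for all roots $\alpha$ of $H$. It is a definable
function of $\gamma$. Define $Z_H$ and $Z_H\reg$ relative to $M$. Then
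$z=\gamma u^{-1}$ lies in $Z_H\reg$.

Casselman's theorem gives $\Theta_\pi(\gamma)=\Theta_{\pi_U}(\gamma)$, where
$\pi_U$ is the unnormalized Jacquet module (\cite{casselman}; see \cite{MS2}
for arbitrary characteristic). The length of $\pi_U$ is bounded. We claim
that the wild parameter of each of its constituents is contained in $S(\pi)$.
Suppose that $K_y\cap M$ acts by $\theta$ on a non-zero vector
$\bar v\in V_U$, and lift $\bar v$ to a vector $v\in V$ with the same
property. The group $K_y$ has an Iwahori decomposition with respect to $P$,
and $\theta$ is trivial on the two unipotent factors. After translating by a
suitable central element of $M$, we may assume that $v$ is fixed by the
factor opposite to $U$. Then $e_yv$ has image $\bar v\neq0$, which proves the
claim.

Applying Proposition \ref{prop:tame} to the constituents, we obtain
\begin{equation}\label{eq:final}
\Theta_{\pi_U}(zh)=\sum_\chi\chi(z)\,\tau_\chi(h)
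\qquad(z\in Z_H\reg,\ h\in H_{0+}).
\end{equation}
The number of terms is bounded, and each $\tau_\chi$ has spectrum in
$S(\pi)$. We may assume that the $\chi$ are linearly independent on
$Z_H\reg$. This set is stable under $Z(H)^\circ_{0+}$, so $\tau_\chi$
transforms under that group by $\chi$. By \eqref{eq:central}, $\tau_\chi$ has
spectrum in
\[
S^\chi=\{\lambda\in S(\pi):\lambda=\chi\text{ on }Z(H)^\circ_{0+}\}.
\]

For $\lambda\in S^\chi_T$, the map $zu\mapsto\chi(z)\lambda(u)$ is a
quasi-character of the open subgroup $Z_H\times(T\cap H\der)_{0+}$ of $T$,
and it agrees with $\lambda$ on $T_{0+}$. Choose an extension
$\xi_{\chi,\lambda}$ to $T$. We let $\Xi(\pi,T)$ consist of these
quasi-characters, for all the strata. It has bounded size, and satisfies
Theorem \ref{thm:chambers}(2).

As $\gamma$ runs over a chamber, $u$ stays in one coset $u_0T^H(u_0)$. By
Proposition \ref{prop:chamber}, $\tau_\chi$ is a linear combination of the
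$\lambda\in S^\chi_T$ on this coset. With \eqref{eq:final}, this proves
Theorem \ref{thm:chambers}(1).

By Proposition \ref{prop:motivic}, we also have
$\tau_\chi(u)=\sum_{\lambda\in S^\chi_T}\lambda(u)c_{\chi,\lambda}(u)$, with
$c_{\chi,\lambda}$ motivic. Hence, on the stratum,
\[
\Theta_\pi(\gamma)=\sum_{\chi,\lambda}\xi_{\chi,\lambda}(\gamma)\,
c_{\chi,\lambda}(u(\gamma)).
\]
The stratum and the map $\gamma\mapsto u(\gamma)$ are definable. This proves
Theorem \ref{thm:motivic}.\qed

\section{Concluding remarks and future questions}

\subsection{Toward a generic character table}
Theorem \ref{thm:motivic} describes each row of the character table of $G$ by
a bounded amount of data. The proof also locates these data: they are
determined by the traces of Lemma \ref{lem:trace} on finite-dimensional
spaces $V_y$, for $\pi$ and its Jacquet modules. We have not parameterized
the rows. In particular, we do not claim that the numbers $a_i$ depend
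definably on $\pi$. This is the counterpart, in our setting, of the question
about formal degrees that is left open in \cite{CCGS}.

\subsection{Future questions}
We have not tried to optimize $p_0$. The proof of Theorem \ref{thm:chambers}
does not use motivic integration, and it would be interesting to know whether
it can be carried out whenever $G$ is tame and $p$ does not divide $|W|$. One
would also like formulas for the coefficients on a chamber, analogous to the
discrete series constants of real groups. Propositions \ref{prop:span} and
\ref{prop:radial} give a recursion for them in terms of exponential sums over
the residue field.

\end{document}
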